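\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
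\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\let\phi\varphi

\begin{document}
\title{A Weyl law that is uniform under collapse, via pull-back metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on a closed $n$-manifold with $\Ric\ge-(n-1)$ and diameter at most $D$, the remainder in Weyl's law is at most $C(n,D)\lambda^{n-1}$. No lower bound on the volume is assumed. The proof combines the divergence formula for pull-back metrics of eigenmaps with a covering theorem: every unit ball is covered by non-collapsed balls with $\sum r_i^{n-1}\le C(n)$. It also follows that collapsed $\RCD(K,n)$ spaces have locally finite $\HH^{n-1}$ measure, and that for $n\ge3$ the error term in Colding-Minicozzi's Weyl type bound for harmonic functions is $C(n)d^{n-2}$. Examples show that these exponents are optimal.
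\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a closed Riemannian manifold, let $0=\lambda_0^2<\lambda_1^2\le\cdots$ be the eigenvalues of $-\Delta$, and put $N(\lambda):=\#\{j:\lambda_j\le\lambda\}$. The theorem of Avakumovi\'c, Levitan and H\"ormander (see \cite{Hormander}) states that
\begin{equation}\label{eq:weyl}
\left|N(\lambda)-c_n\vol(M)\lambda^n\right|\le C\lambda^{n-1}\quad(\lambda\ge1),\qquad c_n:=\frac{\omega_n}{(2\pi)^n},
\end{equation}
where $C$ depends on $(M^n,g)$.

Our goal is to choose $C$ in terms of the dimension, a lower Ricci bound and an upper diameter bound alone. The volume may then be arbitrarily small, so \eqref{eq:weyl} survives along collapsing sequences.

We first recall what these three data were known to control. By Buser and Gromov \cite{Buser,Gromov}, for large $\lambda$ the function $N(\lambda)$ lies between a multiple of $\vol(M)\lambda^n$ and a multiple of $\lambda^n$. The two bounds drift apart as the volume tends to zero. Optimal remainders are known when the first derivatives of the coefficients have a suitable modulus of continuity (see \cite{BI,Mikkelsen}). Quantitative remainders are known under bounds on the sectional curvature and the injectivity radius \cite{CPR}. For Euclidean domains, the question of a uniform remainder is raised in \cite[Question 1.1]{JL}, where estimates with a logarithmic loss are proved and surveyed. We know of no earlier estimate that saves a power of $\lambda$ and depends only on the three data above.

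Limits of such manifolds are $\RCD(K,n)$ spaces, that is, metric measure spaces $(X,\dist,\meas)$ with Hilbertian $H^{1,2}$ which have Ricci curvature at least $K$ and dimension at most $n$ in the synthetic sense. We call such a space \emph{collapsed} if $\HH^n(X)=0$. Otherwise $\meas$ is a multiple of $\HH^n$, and the leading term of \eqref{eq:weyl} is valid \cite{AHT,ZZ}. Collapse can change the picture considerably. Dai-Honda-Pan-Wei \cite{DHPW} found collapsed limits whose counting functions grow like a non-integer power or carry a logarithm. Xu \cite{Xu} showed that the total scalar curvature, which is the second coefficient of the heat trace, can blow up along a collapsing sequence with $\Ric>0$ and bounded diameter.

Our analytic tool comes from the work of Honda-Zhu \cite{HZ} on the Einstein tensor. Let $g_t=\sum_je^{-2\lambda_j^2t}\di\phi_j\otimes\di\phi_j$ be the pull-back metric of the heat kernel embedding \cite{BBG,AHPT}. Building on \cite{Honda}, they use the formula
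\begin{equation}\label{eq:HZ}
\int_X\langle g_t,\nabla\omega\rangle\di\meas=-\frac14\int_X\langle\omega,\di_x\Delta_xp(x,x,2t)\rangle\di\meas,
\end{equation}
where $p$ is the heat kernel, as a substitute for the Bianchi identity. It involves no curvature and only one $L^2$ derivative of the $1$-form $\omega$. We apply the same identity to the pull-back metrics of narrow spectral windows.

The main result is the following.

\begin{theorem}[Weyl's law without a volume bound]\label{thm:main}
Let $n\ge2$ be an integer and let $(X,\dist,\meas)$ be a compact $\RCD(-(n-1),n)$ space which is covered by $\NN$ balls of radius $1$. If $X$ is not collapsed, assume that it has no boundary. Then
\begin{equation}\label{eq:main}
\left|N(\lambda)-c_n\HH^n(X)\lambda^n\right|\le C(n)\,\NN\lambda^{n-1},\qquad\forall\lambda\ge1.
\end{equation}
\end{theorem}

This covers all closed manifolds with $\Ric\ge-(n-1)$ and all their compact limits, and $\NN\le C(n,D)$ when the diameter is at most $D$. If $\Ric\ge0$, scaling turns \eqref{eq:main} into
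\[
\left|N(\lambda)-c_n\vol(M)\lambda^n\right|\le C(n)(1+D\lambda)^{n-1},\qquad\forall\lambda\ge0.
\]

Formula \eqref{eq:HZ} will show that a non-collapsed ball of radius $r$ contributes $O((r\lambda)^{n-1})$ to the remainder. What removes the volume bound is the next theorem, in which a boundary is allowed.

\begin{theorem}[Covering by non-collapsed balls]\label{thm:cover}
For each integer $n\ge2$ there is $C=C(n)$ with the following property. Let $(X,\dist,\meas)$ be an $\RCD(-(n-1),n)$ space, $x\in X$ and $r\in(0,1]$. Then $B_1(x)$ is covered by balls $B_{r_i}(x_i)$ with $r\le r_i\le1$ such that
\[
\sum_ir_i^{n-1}\le C,\qquad\text{and for each $i$,}\quad r_i\le Cr\quad\text{or}\quad\HH^n(B_{r_i}(x_i))\ge C^{-1}r_i^n.
\]
Moreover, the number of balls of radius $r$ needed to cover $B_1(x)$ is at most
\begin{equation}\label{eq:packing}
C\left(\HH^n(B_1(x))\,r^{-n}+r^{1-n}\right).
\end{equation}
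\end{theorem}

On a smooth manifold all sufficiently small balls near $x$ satisfy the second alternative, so the first can be omitted. Cheeger-Colding \cite{CC} and De Philippis-Gigli \cite{DG} proved that collapsed spaces have Hausdorff dimension at most $n-1$. From \eqref{eq:packing} we get at once a bound on the measure.

\begin{corollary}\label{cor:measure}
Every unit ball in a collapsed $\RCD(-(n-1),n)$ space has $\HH^{n-1}$ measure at most $C(n)$.
\end{corollary}

Next let $M^n$ be complete and non-compact with $\Ric\ge0$. Put $V_M:=\lim_{R\to\infty}R^{-n}\vol(B_R)$, and let $h_d(M)$ be the dimension of the space of harmonic functions of polynomial growth of order at most $d$. Colding-Minicozzi \cite{CM} proved that $h_d(M)\le C(n)V_Md^{n-1}+o(d^{n-1})$; see \cite{Huang} for asymptotics under further assumptions. We obtain the optimal error term.

\begin{corollary}\label{cor:harmonic}
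If $n\ge3$, then $h_d(M)\le C(n)\left(V_Md^{n-1}+d^{n-2}\right)$ for all $d\ge1$.
\end{corollary}

Section \ref{sec:sharp} shows that the exponents above cannot be lowered. Our constants come from compactness arguments and are not explicit, and we do not prove \eqref{eq:main} for non-collapsed spaces with boundary.

Several other ideas are borrowed. Lemma \ref{lem:split} is the weighted maximal function argument for splitting maps, as in \cite{BPS}, and the iterated coverings are in the spirit of \cite{CJN}. Proposition \ref{prop:line} sharpens a step in the dimension estimates of \cite{CC,DG}. Lemma \ref{lem:sum} is a sum rule of Harrell-Stubbe type \cite{HS}, and Proposition \ref{prop:cluster} uses a Morawetz multiplier \cite{Morawetz}. Corollary \ref{cor:harmonic} is deduced from \eqref{eq:packing} by the counting method of \cite{CM,Li}.

\section{$\RCD$ spaces and the heat kernel}

We use the calculus of \cite{Gigli}. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$. For a map $u=(u_a)$ into $\R^j$ we write $E_u:=(\langle\nabla u_a,\nabla u_b\rangle)_{a,b}$. Recall that $|\nabla E_u|\le C|\nabla u||\Hess u|$.

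\subsection{Convergence and collapse}

Let $\XX_n$ be the set of pointed $\RCD(-(n-1),n)$ spaces, including the point, with measures taken up to a constant factor. It is compact and metrizable in the pointed measured Gromov-Hausdorff topology. For $r\le1$ we write $X_{x,r}\in\XX_n$ for $(X,r^{-1}\dist,\meas,x)$. We need the following known facts.

\begin{enumerate}
\item[(R1)] The ratio $\meas(B_r(x))/V_n(r)$ is non-increasing, where $V_n(r)$ is the volume of a hyperbolic ball. For $r\le1$ we have $\fint_{B_r}|f-\fint_{B_r}f|\le Cr\fint_{B_{2r}}|\nabla f|$ \cite{Rajala}. There are \emph{good cut-off functions} between concentric balls of radii comparable to $r$, with $r|\nabla\zeta|+r^2|\Delta\zeta|\le C$ \cite{MN}.

\item[(R2)] The function $\HH^n(B_r(x))$ is continuous on $\XX_n$, and either $\HH^n(X)=0$ or $\meas$ is a multiple of $\HH^n$ \cite[Thm.1.3, 1.4]{DG}, \cite{BGHZ}. In the second case $\HH^n(B_r(x))\le V_n(r)$, almost every tangent cone is $\R^n$, the tangent module has dimension $n$, and $\Delta f=\tr\Hess f$ \cite{DG,Han}. An $\RCD(0,n)$ space with $\HH^n(B_r(x))=\omega_nr^n$ for all $r$ is $\R^n$ \cite{DG}.

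\item[(R3)] A non-collapsed space \emph{has no boundary} if its singular strata satisfy $\mathcal S^{n-1}=\mathcal S^{n-2}$. Then the points where $\HH^n$ has density less than one form a set of dimension at most $n-2$ \cite{DG}. Non-collapsed limits of spaces without boundary have no boundary \cite[Thm.1.6]{BNS}.

\item[(R4)] Let $X$ be an $\RCD(0,n)$ space. An isometric splitting $X=\R^j\times Y$ is a splitting of metric measure spaces, where $Y$ is $\RCD(0,n-j)$ or a point. A harmonic map $u:X\to\R^j$ with $E_u=I$ is the projection of such a splitting \cite{GigliSplit,ABS}. If $F\ne\emptyset$ and $r^{-n}\meas(B_r(z))$ is independent of $r$ for each $z\in F$, then $X$ is isometric to a product $\R^a\times C(W)$ with a metric cone, and $F\subset\R^a\times\{\text{vertex}\}$ \cite{DGcone,ABS}.

\item[(R5)] Let $X_i\to X$ in $\XX_n$, and let uniformly Lipschitz functions $f_i$ converge locally uniformly to $f$. If the $\Delta f_i$ are measures whose total variations tend to zero on bounded sets, then $f$ is harmonic. If the $f_i$ are harmonic, then they converge strongly in $H^{1,2}_{\rm loc}$, and scalar products of such gradients converge strongly in $L^1_{\rm loc}$. On any given ball, a harmonic function on $X$ is a strong limit of harmonic functions on $X_i$ \cite{AH}.
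\end{enumerate}

By (R2), limits and tangent cones of collapsed spaces are collapsed. Also, if $\R^j\times Y$ is a collapsed $\RCD(0,n)$ space, then $\HH^{n-j}(Y)=0$, since otherwise the product would have $\R^n$ as a tangent cone. In particular, the only collapsed $\RCD(0,n)$ space that splits off $\R^{n-1}$ is $\R^{n-1}$ itself.

\subsection{The heat kernel}

Let $X$ be compact. Choose a real orthonormal basis of eigenfunctions, $-\Delta\phi_j=\lambda_j^2\phi_j$; they are Lipschitz. Given $\lambda\ge1$, let $P$ be the heat semigroup at time $\lambda^{-2}$ and let $p(x,y)$ be its kernel. By \cite{JLZ} and \cite[Thm.6.5]{AGS},
\begin{equation}\label{eq:heat}
p(x,y)\le\frac{Ce^{-\lambda^2\dist(x,y)^2/5}}{\meas(B_{1/\lambda}(x))},\qquad|\nabla Pf|^2\le C\lambda^2P(f^2).
\end{equation}
For $J\subset\{j:\lambda_j\le2\lambda\}$ put
\[
e_J:=\sum_{j\in J}\phi_j^2,\qquad\sigma_J:=e_J+\lambda^{-2}\tr\sum_{j\in J}\di\phi_j\otimes\di\phi_j.
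\]
The tensor in the last term is the pull-back metric of the eigenmap $(\phi_j)_{j\in J}$.

\begin{lemma}\label{lem:heat}
We have $\sigma_J\le CPe_J$ and $Pe_J\le(Pe_J^2)^{1/2}\le C/\meas(B_{1/\lambda}(\cdot))$. In particular $\int_B\sigma_J\di\meas\le C(n,L)$ for every ball $B$ of radius at most $L/\lambda$.
\end{lemma}

\begin{proof}
Since $\phi_j=e^{\lambda_j^2/\lambda^2}P\phi_j$, the first bound follows from Jensen's inequality and \eqref{eq:heat}. By \eqref{eq:heat} and (R1),
\[
e_J(y)\le e^4p(y,y)\le Ce^{C\lambda\dist(x,y)}/\meas(B_{1/\lambda}(x)),\qquad\int_Xp(x,y)e^{C\lambda\dist(x,y)}\di\meas(y)\le C.
\]
These give the second bound, and the last assertion follows by doubling.
\end{proof}

\subsection{Two covering lemmas}

\begin{lemma}[Iteration]\label{lem:iterate}
Let $A\subset X$, $s\in[\frac12,n-1]$ and $0\le\tau\le\rho$. Consider a class of sets, each with a given cost. Suppose that for all $y\in A$ and all positive $r\in[\tau,\rho]$, the set $A\cap B_r(y)$ is covered by
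\begin{itemize}
\item sets of the class with total cost at most $Lr^s$, and
\item balls of radii $r_i\ge\tau$ with $\sum r_i^s\le4^{-n}r^s$.
\end{itemize}
Then for $y\in A$, the set $A\cap B_\rho(y)$ is covered by sets of the class with total cost at most $2L\rho^s$, up to an $\HH^s$-null set which is empty if $\tau>0$.
\end{lemma}

\begin{proof}
Discard the balls that miss $A$, and replace each of the others by a ball of twice the radius centred in $A$. The new radii lie in $[\tau,r/2]$, and the sum of their $s$-th powers is at most $r^s/2$. Now repeat. After $k$ steps the cost is at most $2L\rho^s$ and the remaining balls satisfy $\sum r_i^s\le2^{-k}\rho^s$. If $\tau>0$, no ball remains for large $k$.
\end{proof}

\begin{lemma}[Persistence of splitting]\label{lem:split}
Let $1\le j\le n$ and $\eta,\delta\in(0,1)$. There exist $t_1\in(0,\frac1{10})$ and a neighbourhood $\UU$ of $\R^j$ in $\XX_n$ such that every $(X,x)\in\UU$ carries a harmonic map $u:B_4(x)\to\R^j$ with
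\begin{equation}\label{eq:ubounds}
u(x)=0,\qquad|\nabla u|\le C(n),\qquad\fint_{B_4(x)}|\Hess u|^2\le C(n),
\end{equation}
and with the following property. For each $\tau\in[0,t_1]$ there are balls of radii $r_i\in[\tau,1]$ with $\sum r_i^{n-3/2}\le\eta$ such that every $z\in B_1(x)$ outside these balls satisfies
\[
\fint_{B_t(z)}|E_u-I|\le\delta\qquad\text{for all positive }t\in[\tau,t_1].
\]
\end{lemma}

\begin{proof}
Approximate the coordinates of $\R^j$ by (R5). The gradient estimate for harmonic functions \cite{Jiang} and the Bochner inequality with a good cut-off function give \eqref{eq:ubounds}. By shrinking $\UU$, we can make $\epsilon:=\fint_{B_4(x)}|E_u-I|$ as small as we wish.

Call $z\in B_1(x)$ bad if $t^{3/2}\fint_{B_t(z)}|\Hess u|^2>L$ for some positive $t\in[\tau,\frac15]$. By Vitali's lemma there are disjoint balls $B_{t_i}(z_i)$ of this kind whose fivefold enlargements cover the bad points. By (R1), $t_i^n\le C\meas(B_{t_i}(z_i))/\meas(B_4(x))$. Hence
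\[
\sum_i(5t_i)^{n-3/2}\le\frac CL\fint_{B_4(x)}|\Hess u|^2\le\eta
\]
for a suitable $L=L(n,\eta)$.

If $z$ is not bad, the Poincar\'e inequality bounds the mean oscillation of $E_u$ on $B_t(z)$ by $CL^{1/2}t^{1/4}$ for $t\in[\tau,t_1]$. Summing over dyadic scales gives
\[
\fint_{B_t(z)}|E_u-I|\le CL^{1/2}t_1^{1/4}+Ct_1^{-n}\epsilon.
\]
Choose first $t_1$ and then $\UU$ so that this is at most $\delta$.
\end{proof}

\section{Collapsed regions; proof of Theorem \ref{thm:cover}}

We argue by downward induction on the dimension of the Euclidean factor of a limit space. The property carried through the induction is the following.

\begin{definition}\label{def:tame}
We call $(X,x)\in\XX_n$ \emph{$(\eta,L)$-decomposable} if, for every $\tau\in(0,1]$, the ball $B_1(x)$ is covered by two families of balls with radii in $[\tau,1]$:
\begin{enumerate}
\item \emph{final} balls, with $\sum r_i^{n-1}\le L$, each satisfying $r_i\le L\tau$ or $\HH^n(B_{r_i})\ge r_i^n/L$;
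\item \emph{residual} balls, with $\sum r_i^{n-1}\le\eta$.
\end{enumerate}
We call $Y\in\XX_n$ \emph{tame} if for every $\eta>0$ there is $L$ such that all spaces in some neighbourhood of $Y$ are $(\eta,L)$-decomposable.
\end{definition}

Only small $\tau$ matter: for $\tau\ge\tau_0$ and $L\ge1/\tau_0$, the ball $B_1(x)$ is itself final. Likewise, every non-collapsed $Y$ is tame by (R2).

\subsection{Spaces close to $\R^{n-1}$}

\begin{proposition}\label{prop:base}
The space $\R^{n-1}\in\XX_n$ is tame.
\end{proposition}

\begin{proof}
\textbf{Step 1.} There is $\delta=\delta(n)\in(0,1)$ with the following property. Let $t\le\delta^2$, and let $u:B_{t/\delta}(z)\to\R^{n-1}$ be harmonic and satisfy the gradient bound in \eqref{eq:ubounds}. Assume that
\[
\fint_{B_s(z)}|E_u-I|\le\delta\quad(t\le s\le t/\delta),\qquad\HH^n(B_t(z))\le\delta t^n.
\]
Then $|u(z)-u(z')|\ge t/2$ whenever $\dist(z,z')=t$.

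Suppose not, and rescale counterexamples with $\delta\to0$ by $1/t$. By (R2) and (R5), a subsequence converges to a collapsed $\RCD(0,n)$ space with a harmonic map to $\R^{n-1}$ satisfying $E_u=I$. By (R4) this space is $\R^{n-1}$ and the map is an isometry, a contradiction.

\textbf{Step 2.} Given $\eta$, apply Lemma \ref{lem:split} with $j=n-1$ and this $\delta$. Put $t_0:=\delta\min\{t_1,\delta\}$, and let $(X,x)\in\UU$ and $\tau\le t_0$. The balls given by the lemma are the residual balls. Let $G$ be the rest of $B_1(x)$.

For $z\in G$, let $r(z)$ be the largest $t\in[\tau,t_0]$ with $\HH^n(B_t(z))\ge\delta t^n$, and put $r(z):=\tau$ if there is none. Choose $z_i\in G$ such that, with $r_i:=r(z_i)$, the balls $B_{r_i}(z_i)$ are disjoint and the balls $B_{5r_i}(z_i)$ cover $G$. Each of the latter satisfies one of the two alternatives in Definition \ref{def:tame}, with $L=5^n/\delta$.

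For $i\ne k$ we have $\dist(z_i,z_k)\ge r_i+r_k$, because $X$ is geodesic. If also $\dist(z_i,z_k)\le t_0$, then Step 1 applies with $t=\dist(z_i,z_k)>r_i$ and gives
\[
|u(z_i)-u(z_k)|\ge(r_i+r_k)/2.
\]
So for the points $z_i$ in any one set of diameter at most $t_0$, the Euclidean balls $B_{r_i/2}(u(z_i))$ are disjoint. They lie in a ball of radius $C$ in $\R^{n-1}$. Since $B_1(x)$ is a union of $Ct_0^{-n}$ such sets, $\sum r_i^{n-1}\le Ct_0^{-n}$.
\end{proof}

\subsection{Tangent cones of collapsed spaces}

\begin{proposition}\label{prop:line}
Let $n\ge2$ and let $Y\in\XX_n$ be collapsed. Then at $\HH^{n-1}$-almost every point of $Y$, every tangent cone splits off a line.
\end{proposition}

\begin{proof}
We may assume that $Y$ is not a point. By (R1), the limit $\Theta(y):=\lim_{r\to0}r^{-n}\meas(B_r(y))$ exists in $(0,\infty]$.

\textbf{Step 1.} We show that $\{\Theta<\infty\}$ is $\HH^{n-1}$-null. For each $\epsilon>0$ this set is the union over $k$ of
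\[
F_{\epsilon,k}:=\left\{y:\Theta(y)<\infty,\ \left|\frac{\meas(B_r(y))}{\Theta(y)r^n}-1\right|\le\epsilon\text{ for all }r\le\frac1k\right\}.
\]
We claim that for each $\gamma\in(0,\frac12)$ there is $\epsilon$ such that, for all $y\in F_{\epsilon,k}$ and $r\le\epsilon/k$, the set $F_{\epsilon,k}\cap B_r(y)$ is covered by $C\gamma^{2-n}$ balls of radius $\gamma r$.

Otherwise, rescale counterexamples with $\epsilon\to0$. A subsequence converges to a collapsed $\RCD(0,n)$ space $Z$, and the sets converge to a compact set $F\ne\emptyset$ in the closed unit ball. At each point of $F$, the measure of a ball of radius $s$ is proportional to $s^n$. By (R4), $F$ lies in a copy of $\R^a$ that splits off $Z$. If $a\ge n-1$, then $Z=\R^{n-1}$, which has the wrong volume growth. So $a\le n-2$, and $F$ is covered by $C\gamma^{2-n}$ balls of radius $\gamma/2$. This is a contradiction, and the claim follows.

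Choose $\gamma$ with $C\gamma^{2-n}(2\gamma)^{n-1}<1$. Iterating the claim, with the balls doubled and recentred on $F_{\epsilon,k}$, gives $\HH^{n-1}(F_{\epsilon,k})=0$.

\textbf{Step 2.} Fix $q\in Y$. By Laplacian comparison \cite{GigliDiff}, $\Delta\dist_q$ is a Radon measure on $Y\setminus\{q\}$. Let $\mu$ be its total variation. By the density theorem for Radon measures, $\limsup_{r\to0}r^{1-n}\mu(B_r(y))<\infty$ for $\HH^{n-1}$-almost every $y\ne q$. Together with Step 1, this gives
\[
\lim_{r\to0}\frac{r\,\mu(B_r(y))}{\meas(B_r(y))}=0\qquad\text{for $\HH^{n-1}$-a.e. }y.
\]
At such a point, consider a tangent cone along $r_i\to0$. A subsequence of $(\dist_q-\dist_q(y))/r_i$ converges to a $1$-Lipschitz function $f$, which is harmonic by (R5). Limits of geodesics towards $q$ give, from every point, a ray along which $f$ decreases at unit speed. So $f$ has slope $1$ everywhere, and $|\nabla f|=1$ a.e.\ by \cite{Cheeger}. By (R4), the tangent cone splits.
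\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}

\begin{proposition}\label{prop:step}
Let $\FF\subset\XX_n$ be a compact set of tame spaces. Let $(Y,y_0)\in\XX_n$ be collapsed, and suppose that at $\HH^{n-1}$-almost every point all tangent cones of $Y$ lie in $\FF$. Then $(Y,y_0)$ is tame.
\end{proposition}

\begin{proof}
For each $\eta>0$, compactness gives $L_\eta$ and a closed neighbourhood $\UU_\eta$ of $\FF$ such that all spaces in a neighbourhood of $\UU_\eta$ are $(\eta,L_\eta)$-decomposable. The sets
\[
A(\eta,k):=\{y\in\overline B_1(y_0):Y_{y,r}\in\UU_\eta\text{ for all }r\le1/k\}
\]
are compact and increase with $k$. For each $\eta$ they exhaust $\overline B_1(y_0)$ up to an $\HH^{n-1}$-null set.

\textbf{Step 1.} The set $A_k:=A(4^{-n},k)$ has finite $\HH^{n-1}$ measure. To see this, apply Lemma \ref{lem:iterate} to $A_k$ with $s=n-1$, $\rho=1/k$ and $\tau>0$, where the class consists of the final balls and the cost is $r_i^{n-1}$. Since $Y$ is collapsed, the final balls have radii at most $L_{4^{-n}}\tau$. The total cost is bounded independently of $\tau$, and we let $\tau\to0$.

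\textbf{Step 2.} Given $\eta$, choose $\eta_k>0$ with $\sum_k\eta_k(1+\HH^{n-1}(A_k))\le c\eta$, where $c$ is small. For each $k$, the disjoint Borel sets
\[
A_{k,i}:=A_k\cap A(\eta_k,i)\setminus A(\eta_k,i-1),\qquad i\ge1,\quad A(\eta_k,0):=\emptyset,
\]
exhaust $A_k$ up to a null set. Cover $A_{k,i}$ by open balls centred in it, of radii at most $1/i$, with $\sum r^{n-1}\le C(\HH^{n-1}(A_{k,i})+2^{-i})$. We say that these balls have type $k$. The part of $\overline B_1(y_0)$ not yet covered is null. Cover it by open balls of radii at most $1$ with $\sum r^{n-1}\le\eta/2$. Now pass to a finite subcover, and let $\tau_0$ be its smallest radius.

If $(X,x)$ is close enough to $(Y,y_0)$, then balls of $X$ with the same radii and nearby centres cover $B_1(x)$. Moreover, those of type $k$ rescale to $(\eta_k,L_{\eta_k})$-decomposable spaces. For $\tau\le\tau_0$, decompose each ball of type $k$ and radius $r$ with the parameter $\tau/r$, and count the balls without a type as residual. The residual balls then satisfy
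\[
\sum r_i^{n-1}\le\frac\eta2+C\sum_k\eta_k(\HH^{n-1}(A_k)+1)\le\eta.
\]
Only finitely many balls were decomposed, so the final balls satisfy Definition \ref{def:tame} with an $L$ independent of $X$ and $\tau$.
\end{proof}

We can now prove the theorem. Let $\FF_0$ be the set of collapsed spaces in $\XX_n$. For $1\le j\le n-1$, let $\FF_j$ be the set of collapsed $\RCD(0,n)$ spaces that split off $\R^j$. These sets are compact, and the only member of $\FF_{n-1}$ is tame by Proposition \ref{prop:base}.

Let $j\le n-2$ and $Y=\R^j\times Y'\in\FF_j$. Apply Proposition \ref{prop:line} to $Y'$ in dimension $n-j$. The exceptional set $Z\subset Y'$ is $\HH^{n-j-1}$-null, so $\R^j\times Z$ is $\HH^{n-1}$-null. At all other points, every tangent cone of $Y$ lies in $\FF_{j+1}$. By Proposition \ref{prop:step} and downward induction, all members of $\FF_0$ are tame.

Thus every space in $\XX_n$ is tame. By compactness, all of them are $(4^{-n},L)$-decomposable for a single $L=L(n)$. Lemma \ref{lem:iterate}, with $A=B_1(x)$, $s=n-1$, $\rho=1$ and $\tau=r$, gives the required cover.

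It remains to prove \eqref{eq:packing}. There are at most $Cr^{1-n}$ balls with $r_i\le Cr$, and each is covered by $C$ balls of radius $r$. If $z\in B_1(x)$ lies in one of the other balls, then $\HH^n(B_{r/2}(z))\ge cr^n$ by (R1) and (R2). So an $r$-separated set of such points has at most $C\HH^n(B_1(x))r^{-n}$ elements. \hfill$\square$

\section{Pull-back metrics of eigenmaps; proof of Theorem \ref{thm:main}}

If $X$ is collapsed, then \eqref{eq:packing} with $r=1/\lambda$ and Lemma \ref{lem:heat} give $N(\lambda)\le C\NN\lambda^{n-1}$, which is \eqref{eq:main}. So in this section $X$ is compact, non-collapsed and without boundary, and $\meas=\HH^n$. Integrals and norms $\|\cdot\|$ are taken in $L^2(X,\meas)$ unless indicated, and $\lambda\ge1$ is fixed.

\subsection{A key formula and a sum rule}

Let $\mathcal V$ be the space of finite sums of vector fields $b\nabla u$, with $b\in H^{1,2}\cap L^\infty$ and $u\in\Lip\cap D(\Delta)$. We have $\nabla(b\nabla u)=\di b\otimes\di u+b\Hess u$, and $\Div V=\tr\nabla V$ by (R2). Write $Vf:=\langle V,\nabla f\rangle$ and
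\[
S_V:=\nabla V+(\nabla V)^{\mathsf T}-(\Div V)g.
\]

\begin{proposition}\label{prop:key}
If $V\in\mathcal V$ and $f,h$ are finite combinations of eigenfunctions, then
\begin{equation}\label{eq:key}
\int S_V(\nabla f,\nabla h)=-\int(\Delta f\,Vh+\Delta h\,Vf).
\end{equation}
\end{proposition}

\begin{proof}
Since $Vh\in H^{1,2}$, we have $-\int\Delta f\,Vh=\int\left(\nabla V(\nabla f,\nabla h)+\Hess h(\nabla f,V)\right)$. Add the same identity with $f$ and $h$ exchanged. The two Hessian terms add up to $V\langle\nabla f,\nabla h\rangle$, whose integral is $-\int\Div V\langle\nabla f,\nabla h\rangle$.
\end{proof}

This is the polarized form of \eqref{eq:HZ}, which one recovers by taking $f=h=e^{-\lambda_j^2t}\phi_j$ and summing over $j$. Define
\begin{gather*}
A_Vf:=2Vf+(\Div V)f,\qquad a_{jk}(V):=\int\phi_kA_V\phi_j=\int(\phi_kV\phi_j-\phi_jV\phi_k),\\
\CC(V):=\sum_{\lambda_j\le\lambda<\lambda_k}a_{jk}(V)^2.
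\end{gather*}
Taking $f=\phi_j$ and $h=\phi_k$ in \eqref{eq:key}, and using $\int V(\phi_j\phi_k)=-\int(\Div V)\phi_j\phi_k$, we get
\begin{equation}\label{eq:matrix}
(\lambda_k^2-\lambda_j^2)\,a_{jk}(V)=\int\left(2S_V(\nabla\phi_j,\nabla\phi_k)+(\lambda_j^2+\lambda_k^2)(\Div V)\phi_j\phi_k\right).
\end{equation}

\begin{lemma}[Sum rule]\label{lem:sum}
For $u\in\Lip\cap D(\Delta)$ and $V\in\mathcal V$,
\[
\Bigl|\sum_{\lambda_j\le\lambda}\int\Bigl((\lambda^2-\lambda_j^2)\phi_j^2\,Vu-\frac12A_{\nabla u}\phi_j\,A_V\phi_j\Bigr)\Bigr|\le\frac14\bigl(\CC(\nabla u)+\CC(V)\bigr).
\]
\end{lemma}

\begin{proof}
Put $u_{jk}:=\int u\phi_j\phi_k$. Integration by parts gives
\[
a_{jk}(\nabla u)=(\lambda_j^2-\lambda_k^2)u_{jk},\qquad\int\phi_j^2\,Vu=-\int u\phi_jA_V\phi_j.
\]
By Parseval's identity, the sum in the statement equals
\[
-\sum_{\lambda_j\le\lambda}\sum_k\Bigl(\lambda^2-\frac{\lambda_j^2+\lambda_k^2}2\Bigr)u_{jk}\,a_{jk}(V).
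\]
The summand is antisymmetric in $(j,k)$, so the terms with $\lambda_k\le\lambda$ cancel. For $\lambda_j\le\lambda<\lambda_k$, the bracket has absolute value at most $\frac12(\lambda_k^2-\lambda_j^2)$. Such a term is therefore bounded by $\frac12|a_{jk}(\nabla u)||a_{jk}(V)|$.
\end{proof}

\subsection{Spectral windows on a non-collapsed ball}

In this subsection and the next we fix $o\in X$ with $\meas(B_1(o))\ge v>0$, and constants may depend on $v$. Nothing is assumed about volumes elsewhere in $X$. By (R1), $\meas(B_{1/\lambda}(x))\ge c\lambda^{-n}$ for $x\in B_2(o)$.

\begin{definition}
A \emph{chart} of radius $s\le1$ and centre $y$ is a map $u:X\to\R^n$ with components in $\Lip\cap D(\Delta)$, supported in $B_s(y)$, such that
\[
|\nabla u|\le C_*,\qquad\int|\Hess u|^2\le C_*s^{n-2}.
\]
Here $C_*=C_*(n)$ is the constant given by the construction in Appendix \ref{app:charts}. Put $\delta_u:=|E_u-I|$. The \emph{core} of $u$ is the set $\{\delta_u\le\frac18\}$, and its \emph{cut-off} is $\theta_u:=\min\{1,(2-8\delta_u)_+\}$.
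\end{definition}

The cut-off equals one on the core, vanishes where $\delta_u\ge\frac14$, and satisfies $|\nabla\theta_u|\le C|\Hess u|$. The next lemma is proved in Appendix \ref{app:charts}. It is the only place where the absence of boundary is used.

\begin{lemma}\label{lem:charts}
Up to a null set, $B_1(o)$ is covered by the cores of countably many charts with centres in $B_1(o)$ and radii $s_l$ satisfying $\sum_ls_l^{n-3/2}\le C$.
\end{lemma}

For $1\le w\le\lambda$ put $J_w:=\{j:|\lambda_j-\lambda|\le w\}$, $e_w:=e_{J_w}$ and $\sigma_w:=\sigma_{J_w}$.

\begin{proposition}\label{prop:cluster}
There is $C_0=C_0(n,v)$ such that every chart $u$ of radius $s$ with centre in $B_1(o)$ satisfies
\begin{align}
\int_{\{\delta_u\le1/4\}}(\sigma_w-C_0w\lambda^{n-1})_+^2&\le C\lambda^{2n-2}(ws^{n-1}+s^{n-2}),\label{eq:excess}\\
\int_{\{\delta_u\le1/4\}}\sigma_w&\le C\lambda^{n-1}(ws^n+s^{n-1}).\label{eq:mass}
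\end{align}
\end{proposition}

\begin{proof}
Since $\{\delta_u\le\frac14\}$ has measure at most $Cs^n$, \eqref{eq:mass} follows from \eqref{eq:excess} by Cauchy-Schwarz. Put $\chi:=\min\{1,(2-4\delta_u)_+\}$ and $M:=|\Hess u|$. Then
\[
|\nabla\chi|\le CM,\qquad\|\chi\|^2\le Cs^n,\qquad\|M\|^2\le Cs^{n-2}.
\]
The tangent module has dimension $n$, so $|\di u(\xi)|^2\ge\frac12|\xi|^2$ where $\chi>0$.

\textbf{Step 1.} For a finite combination $f$ of eigenfunctions put
\[
\mathsf e:=|\nabla f|^2+\lambda^2f^2,\qquad\mathsf r:=\Delta f+\lambda^2f,\qquad\mathcal E:=\int\left(\chi M\mathsf e+\chi^2|\mathsf r|\mathsf e^{1/2}\right).
\]
We claim that
\begin{equation}\label{eq:morawetz}
P(\chi^2f^2)(x)\le C\lambda^{n-3}\mathcal E,\qquad\forall x\in B_2(o).
\end{equation}

Let $\ell:=L/\lambda$, where $L\ge1$ will be chosen below. For $z\in\R^n$ put $q:=(\ell^2+|z|^2)^{1/2}$, $\kappa:=\ell q^{-2}$ and $Z:=z/(\ell+q)$. The matrix $DZ$ is symmetric with least eigenvalue $\ell/(q(\ell+q))$, and
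\[
|Z|\le1,\qquad DZ\ge\tfrac12\kappa I,\qquad|DZ|\le Cq^{-1},\qquad|D^2Z|+|D\kappa|\le Cq^{-2}.
\]
We evaluate these functions at $z=u(\cdot)-u(x)$, and define
\[
V:=\chi^2\sum_aZ_a\nabla u_a,\qquad\beta:=\sum_{a,b}\partial_bZ_a\,(E_u)_{ab},\qquad\mathcal I:=\int\chi^2\kappa\,\mathsf e.
\]
Then
\[
\nabla V(\xi,\xi)\ge(\tfrac14\chi^2\kappa-C\chi M)|\xi|^2,\qquad|\Div V-\chi^2\beta|\le C\chi M.
\]

Let $b$ be either $\chi^2\beta$ or $\chi^2\kappa$. Since $q^{-1}\le\lambda$, we have $|b|\le C\lambda\chi^2$ and $|\nabla b|\le C\chi^2\kappa/\ell+C\lambda\chi M$. Using $|f||\nabla f|\le\mathsf e/(2\lambda)$, we find
\begin{equation}\label{eq:lagr}
\Bigl|\int b\,(|\nabla f|^2-\lambda^2f^2)\Bigr|=\Bigl|\int\bigl(f\langle\nabla b,\nabla f\rangle+bf\mathsf r\bigr)\Bigr|\le\frac CL\mathcal I+C\mathcal E,
\end{equation}
with $C$ independent of $L$. The key formula \eqref{eq:key} with $h=f$ reads
\[
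2\int\nabla V(\nabla f,\nabla f)=\int\Div V\,(|\nabla f|^2-\lambda^2f^2)-2\int\mathsf r\,Vf.
\]
By \eqref{eq:lagr} with $b=\chi^2\beta$, this gives $\int\chi^2\kappa|\nabla f|^2\le CL^{-1}\mathcal I+C\mathcal E$. By \eqref{eq:lagr} with $b=\chi^2\kappa$, the same bound holds for $\mathcal I$. Fixing $L=L(n)$ large, we obtain $\mathcal I\le C\mathcal E$.

Since $u$ is $C$-Lipschitz, $\kappa\ge c\lambda/(1+\lambda^2\dist(x,\cdot)^2)$. So $p(x,\cdot)\le C\lambda^{n-1}\kappa$ by \eqref{eq:heat}, and \eqref{eq:morawetz} follows.

\textbf{Step 2.} We move $\chi$ across $P$. Put $\Gamma(x)^2:=\int p(x,y)|\chi(x)-\chi(y)|^2\di\meas(y)$. The spectral theorem gives
\[
\|\Gamma\|^2=2\int\chi(\chi-P\chi)\le2\lambda^{-2}\|\nabla\chi\|^2\le C\lambda^{-2}\|M\|^2.
\]
By Cauchy-Schwarz, for every bounded $h$ and $k=1,2$,
\begin{equation}\label{eq:move}
|\chi^kPh-P(\chi^kh)|\le2\Gamma\,(Ph^2)^{1/2}.
\end{equation}
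As $\chi$ vanishes outside $B_2(o)$, Lemma \ref{lem:heat} now yields
\begin{equation}\label{eq:sigma}
\chi^k\sigma_w\le CP(\chi^ke_w)+C\lambda^n\Gamma,\qquad k=1,2.
\end{equation}

\textbf{Step 3.} For $x\in X$ let $f_x:=\sum_{j\in J_w}\phi_j(x)\phi_j$, with corresponding $\mathsf e_x$ and $\mathsf r_x$. Put
\[
H_1(x):=\lambda^{-2}\int\chi M\mathsf e_x,\qquad H_2(x):=\lambda^{-2}\int\chi^2|\mathsf r_x|\mathsf e_x^{1/2}.
\]
We have $Pf_x(x)\ge e^{-4}e_w(x)$. For $x\in B_2(o)$ we also have $P(f_x^2)(x)\le e_w(x)Pe_w(x)\le C\lambda^{2n}$. So \eqref{eq:move}, Jensen's inequality and \eqref{eq:morawetz} give
\begin{equation}\label{eq:point}
\chi^2e_w^2\le C\lambda^{n-1}(H_1+H_2)+C\lambda^{2n}\Gamma^2\qquad\text{on }X.
\end{equation}
Note that $|\lambda^2-\lambda_j^2|\le3\lambda w$ on $J_w$. Orthonormality, used in either variable, and Cauchy-Schwarz show that
\[
\int H_1=\int\chi M\sigma_w,\qquad\int H_2\le3w\int\chi^2\sigma_w,\qquad H_2\le Cwe_w.
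\]

First integrate \eqref{eq:point} and use \eqref{eq:sigma} with $k=1$. This gives
\[
\|\chi\sigma_w\|^2\le C\lambda^{n-1}(\|M\|+w\|\chi\|)\|\chi\sigma_w\|+C\lambda^{2n-2}\|M\|^2,
\]
and hence $\|\chi\sigma_w\|\le C\lambda^{n-1}(\|M\|+w\|\chi\|)$.

Next multiply \eqref{eq:point} by $\chi^2$ and use the pointwise bound on $H_2$. Solving the resulting quadratic inequality, we get
\[
\chi^2e_w\le Cw\lambda^{n-1}+Ch,\qquad h^2:=\lambda^{n-1}H_1+\lambda^{2n}\Gamma^2.
\]
By the previous bound,
\[
\|h\|^2\le C\lambda^{2n-2}\|M\|(\|M\|+w\|\chi\|)\le C\lambda^{2n-2}(s^{n-2}+ws^{n-1}).
\]
Finally, \eqref{eq:sigma} with $k=2$ gives $\chi^2\sigma_w\le C_0w\lambda^{n-1}+CPh+C\lambda^n\Gamma$. Since $\chi=1$ on $\{\delta_u\le\frac14\}$, this proves \eqref{eq:excess}.
\end{proof}

\subsection{Transitions across the level $\lambda$}

\begin{proposition}\label{prop:comm}
If $W\in\mathcal V$ is supported in $B_1(o)$ and $|W|\le1$, then
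\[
\CC(W)\le C\lambda^{n+1}\Lambda,\qquad\Lambda:=1+\|\nabla W\|^2.
\]
\end{proposition}

\begin{proof}
We group the pairs $\lambda_j\le\lambda<\lambda_k$ according to the size of $\lambda_k-\lambda_j$. Let $u^l$ be the charts of Lemma \ref{lem:charts}. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\sum_{j,k\in J_w}a_{jk}(V)^2\le4\lambda^2\int|V|^2\sigma_w,\qquad\forall V\in\mathcal V.
\end{equation}

\textbf{Step 1.} Pairs with $\lambda_k-\lambda_j\le1$ lie in $J_1$. Summing \eqref{eq:mass} over the charts gives $\int_{B_1(o)}\sigma_1\le C\lambda^{n-1}$. By \eqref{eq:bessel}, these pairs contribute at most $C\lambda^{n+1}$.

For pairs with $\lambda_k-\lambda_j>\lambda/2$ we have $\lambda_k^2-\lambda_j^2\ge\frac59\lambda_k^2$. Apply \eqref{eq:matrix}, and then Bessel's inequality for the orthonormal systems $\{\phi_k\}$ and $\{\nabla\phi_k/\lambda_k\}$. By Lemma \ref{lem:heat}, these pairs contribute at most
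\[
C\int|\nabla W|^2\sigma_{\{j:\lambda_j\le\lambda\}}\le C\lambda^n\Lambda.
\]

Every other pair satisfies $w/2<\lambda_k-\lambda_j\le w$ for a power of two $w\in[2,\lambda]$, and then $j,k\in J_w$. Let $\CC_w$ denote the part of $\CC$ coming from these pairs.

\textbf{Step 2.} We claim that for $V\in\mathcal V$ with $|V|\le1$,
\begin{equation}\label{eq:window}
\CC_w(V)\le C\lambda^2\int\min\Bigl\{\frac{|\nabla V|}w,\frac{|\nabla V|^2}{w^2}\Bigr\}\sigma_w.
\end{equation}
Let $Q$ be the matrix with entries \eqref{eq:matrix}, for $j,k\in J_w$. Then $\CC_w(V)\le4(\lambda w)^{-2}\|Q\|_{\rm HS}^2$. Up to sign, $Q$ is the commutator of $\mathrm{diag}(\lambda_j^2-\lambda^2)$ with $(a_{jk}(V))$. These two matrices have operator norms at most $3\lambda w$ and $4\lambda$, so $\|Q\|_{\rm op}\le C\lambda^2w$.

Write $Q=Q'+Q''$ by splitting the integral in \eqref{eq:matrix} over $\{|\nabla V|\le w\}$ and its complement. Bessel's inequality bounds the Hilbert-Schmidt norm of $Q'$. The trace norm of $Q''$ is at most the integral of the pointwise trace norms. Thus
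\[
\|Q'\|_{\rm HS}^2\le C\lambda^4\int_{\{|\nabla V|\le w\}}|\nabla V|^2\sigma_w,\qquad\|Q''\|_{\rm tr}\le C\lambda^2\int_{\{|\nabla V|>w\}}|\nabla V|\sigma_w.
\]
From $\|Q\|_{\rm HS}^2=\langle Q,Q'\rangle+\langle Q,Q''\rangle$ we obtain $\|Q\|_{\rm HS}^2\le\|Q'\|_{\rm HS}^2+2\|Q\|_{\rm op}\|Q''\|_{\rm tr}$. This proves \eqref{eq:window}.

\textbf{Step 3.} Let $\xi$ be the maximum of the finitely many cut-offs $\theta_{u^l}$ with $s_l\ge1/w$, and let $\xi:=0$ if there are none. Lemma \ref{lem:charts} and Proposition \ref{prop:cluster} give
\begin{gather*}
\|\nabla\xi\|^2\le C\sum_{s_l\ge1/w}s_l^{n-2}\le Cw^{1/2},\qquad\int_{\{\xi>0\}}(\sigma_w-C_0w\lambda^{n-1})_+^2\le C\lambda^{2n-2}w,\\
\int_{B_1(o)\cap\{\xi<1\}}\sigma_w\le C\lambda^{n-1}\sum_{s_l<1/w}s_l^{n-1}\le C\lambda^{n-1}w^{-1/2}.
\end{gather*}
By \eqref{eq:bessel}, $\CC_w((1-\xi)W)\le C\lambda^{n+1}w^{-1/2}$. For $V:=\xi W$ we have $\|\nabla V\|^2\le C\Lambda w^{1/2}$, and $\nabla V=0$ a.e.\ on $\{\xi=0\}$. In \eqref{eq:window}, use the quadratic term against $C_0w\lambda^{n-1}$ and the linear term against the excess. This gives
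\[
\CC_w(V)\le C\lambda^{n+1}\left(w^{-1}\|\nabla V\|^2+w^{-1/2}\|\nabla V\|\right)\le C\lambda^{n+1}\Lambda w^{-1/4}.
\]
Hence $\CC_w(W)\le C\lambda^{n+1}\Lambda w^{-1/4}$, which is summable over the powers of two.
\end{proof}

By scaling, if $1/\lambda\le s\le1$, $\meas(B_s(y))\ge vs^n$, and $W\in\mathcal V$ is supported in $B_s(y)$ with $|W|\le1$, then
\begin{equation}\label{eq:scaled}
\CC(W)\le C(n,v)\lambda^{n+1}\left(s^{n-1}+s\|\nabla W\|^2\right).
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

From now on constants depend only on $n$. Put
\[
R(\lambda):=\sum_j(\lambda^2-\lambda_j^2)_+,\qquad T:=\sum_{\lambda_j\le\lambda}\left(n(\lambda^2-\lambda_j^2)\phi_j^2-2|\nabla\phi_j|^2\right),\qquad\sigma:=\sigma_{\{j:\lambda_j\le\lambda\}}.
\]
Then $|T|\le C\lambda^2\sigma$ and $\int T=(n+2)R(\lambda)-2\lambda^2N(\lambda)$. We shall prove that
\begin{equation}\label{eq:ode}
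\left|(n+2)R(\lambda)-2\lambda^2N(\lambda)\right|\le C\NN\lambda^{n+1}.
\end{equation}

\textbf{Step 1. The cover.} Apply Theorem \ref{thm:cover} with $r=1/\lambda$ to each of the $\NN$ unit balls. At most $C\NN\lambda^{n-1}$ of the resulting balls have radius at most $C/\lambda$; we call them small. Every other ball $B_{r_i}(x_i)$ has measure at least $cr_i^n$, and we apply Lemma \ref{lem:charts} to it after rescaling. Altogether we obtain charts $u^l$ with
\begin{equation}\label{eq:total}
\sum_ls_l^{n-1}\le C\sum_ir_i^{n-1}\le C\NN.
\end{equation}
Their cores, together with the small balls, cover almost all of $X$. By (R1) and Lemma \ref{lem:heat}, the ball supporting $u^l$ has measure at least $cs_l^n$, and $\sigma\le C\lambda^n$ on it.

List the charts with $s_l\ge1/\lambda$ so that $s_1\ge\dots\ge s_m$. Put $\theta_l:=\theta_{u^l}$, $\xi_0:=0$, $\xi_l:=\max\{\theta_1,\dots,\theta_l\}$ and $\psi_l:=\xi_l-\xi_{l-1}$. Then $0\le\psi_l\le\theta_l$ and $\sum_l\psi_l=\xi_m$.

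At a given point, let $l_1<l_2<\cdots$ be the indices with $\psi_l>0$. There $\psi_{l_1}=\theta_{l_1}$ and $\psi_{l_i}=\theta_{l_i}-\theta_{l_{i-1}}$ for $i\ge2$. By the locality of gradients and the ordering of the radii,
\begin{equation}\label{eq:partition}
\sum_{l\le m}s_l\|\nabla\psi_l\|^2\le4\sum_{l\le m}s_l\|\nabla\theta_l\|^2\le C\NN.
\end{equation}

Up to a null set, $\{\xi_m<1\}$ lies in the small balls and in the supports of the charts with $s_l<1/\lambda$. So Lemma \ref{lem:heat} and \eqref{eq:total} give
\begin{equation}\label{eq:rest}
\int(1-\xi_m)|T|\le C\lambda^2\Bigl(\NN\lambda^{n-1}+\lambda^n\sum_{s_l<1/\lambda}s_l^n\Bigr)\le C\NN\lambda^{n+1}.
\end{equation}

\textbf{Step 2. One chart.} Fix $l\le m$, write $u=u^l$, and put
\[
V_a:=\psi_l\sum_b(E_u^{-1})_{ab}\nabla u_b,\qquad M_l:=|\Hess u|+|\nabla\psi_l|.
\]
Since $\delta_u\le\frac14$ where $\psi_l>0$, we have $V_a\in\mathcal V$, $|V_a|\le C$ and $|\nabla V_a|\le CM_l$. Moreover $\sum_aV_a\otimes\nabla u_a=\psi_lg$. Therefore $\sum_aV_au_a=n\psi_l$, and
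\[
\Bigl|\frac12\sum_aA_{\nabla u_a}\phi_j\,A_{V_a}\phi_j-2\psi_l|\nabla\phi_j|^2\Bigr|\le CM_l|\phi_j||\nabla\phi_j|+CM_l^2\phi_j^2.
\]
Apply Lemma \ref{lem:sum} to each pair $(u_a,V_a)$ and sum over $a$. Using \eqref{eq:scaled} and $s_l\ge1/\lambda$, we get
\begin{align*}
\Bigl|\int\psi_lT\Bigr|&\le C\sum_a\bigl(\CC(\nabla u_a)+\CC(V_a)\bigr)+C\lambda^n\int(\lambda M_l+M_l^2)\\
&\le C\lambda^{n+1}\left(s_l^{n-1}+s_l\|M_l\|^2\right).
\end{align*}
Summing over $l$ and using \eqref{eq:total}, \eqref{eq:partition} and \eqref{eq:rest} proves \eqref{eq:ode}.

\textbf{Step 3. Integration in $\lambda$.} The function $R$ is locally Lipschitz, with $R'=2\lambda N$ almost everywhere. So \eqref{eq:ode}, which holds for every $\lambda\ge1$, says that
\[
\left|(\lambda^{-n-2}R)'\right|\le C\NN\lambda^{-2}.
\]
For the fixed space $X$ we know that $\lambda^{-n}N(\lambda)\to c_n\HH^n(X)$ \cite{AHT,ZZ}. Hence $\lambda^{-n-2}R(\lambda)\to\frac2{n+2}c_n\HH^n(X)$. Integrating from $\lambda$ to $\infty$ gives
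\[
\left|(n+2)R(\lambda)-2c_n\HH^n(X)\lambda^{n+2}\right|\le C\NN\lambda^{n+1}.
\]
Combining this with \eqref{eq:ode} yields \eqref{eq:main}. \hfill$\square$

\section{Sharpness of the estimates}\label{sec:sharp}

\begin{example}
On the round sphere $\mathbb S^n$, the function $N$ has jumps of order $\lambda^{n-1}$. So the exponent in \eqref{eq:main} cannot be lowered, even for a single manifold.
\end{example}

\begin{example}
Let $M_\epsilon$ be the product of a fixed flat torus $T^{n-1}$ and a circle of length $2\pi\epsilon$. For $\lambda<1/\epsilon$ its counting function is that of $T^{n-1}$, while the Weyl term is a multiple of $\epsilon\lambda^n$. So for $1\le\lambda\le c/\epsilon$ the remainder is at least $c\lambda^{n-1}$, and it exceeds the Weyl term. Hence $\NN$ in \eqref{eq:main} cannot be replaced by any quantity that tends to zero with the volume.

Now take $r=\epsilon$ in Theorem \ref{thm:cover}. Every ball allowed there has radius comparable to $\epsilon$, and at least $c\epsilon^{1-n}$ such balls are needed. So the exponent $n-1$ is optimal in that theorem too. The limit $T^{n-1}$ shows the same for Corollary \ref{cor:measure}.
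\end{example}

\begin{example}
For $M=\R^{n-1}\times\mathbb S^1$ we have $V_M=0$ and $h_d(M)\ge cd^{n-2}$. For $M=\R^n$ we have $h_d(M)\ge cd^{n-1}$. So both terms in Corollary \ref{cor:harmonic} are needed.
\end{example}

\section{Appendices}

\subsection{Proof of Lemma \ref{lem:charts}}\label{app:charts}

Let $\UU$ be the neighbourhood of $\R^n$ given by Lemma \ref{lem:split} for $j=n$, $\eta=4^{-n}$ and $\delta=\frac18$.

\textbf{Step 1.} Suppose that $X_{y,r}\in\UU$ and $r\le\frac14$. Scale the map of Lemma \ref{lem:split} back to $B_{4r}(y)$, and multiply it by a good cut-off function that equals one on $B_{2r}(y)$ and is supported in $B_{3r}(y)$. The product has gradient at most $C(n)$ and Laplacian at most $C(n)/r$. By the integrated Bochner inequality \cite{Gigli}, it is a chart of radius $4r$ for a suitable $C_*(n)$.

Take $\tau=0$ in Lemma \ref{lem:split}. By Lebesgue's differentiation theorem, the core of this chart contains almost all of $B_r(y)$ outside a family of balls with $\sum r_i^{n-3/2}\le4^{-n}r^{n-3/2}$. So Lemma \ref{lem:iterate} gives the following.

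\begin{itemize}
\item[$(*)$] Let $\rho\le\frac14$, and suppose that $X_{y,r}\in\UU$ for all $y\in A$ and $r\le\rho$. Then for $y\in A$, almost all of $A\cap B_\rho(y)$ is covered by the cores of charts centred in $A$, with $\sum s_l^{n-3/2}\le C\rho^{n-3/2}$.
\end{itemize}

\textbf{Step 2.} For a non-collapsed $Z\in\XX_n$ and $\rho\le1$, consider the open set
\[
\mathcal R_\rho(Z):=\{y:\HH^n(B_\rho(y))>(1-\epsilon)V_n(\rho)\}.
\]
By (R1), (R2) and compactness, we can fix $\epsilon=\epsilon(n)\le\frac14$ such that $Z_{y,r}\in\UU$ whenever $y\in\mathcal R_\rho(Z)$ and $r\le\epsilon\rho$.

Given $v'>0$, we claim that there is $\rho=\rho(n,v')$ with the following property. If $(Z,z)$ has no boundary and $\HH^n(B_1(z))\ge v'$, then $\overline B_1(z)\setminus\mathcal R_\rho(Z)$ is covered by finitely many balls with $\sum r_i^{n-3/2}<4^{-n}$.

Otherwise take counterexamples with $\rho\to0$. A subsequence converges to a non-collapsed space without boundary, and the sets converge to a compact set $F$. By (R1) and (R2), the density of $\HH^n$ is at most $1-\epsilon$ at every point of $F$. So $\HH^{n-3/2}(F)=0$ by (R3), and $F$ has a finite cover of the required kind by open balls. This cover transfers to the approximating spaces, a contradiction.

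\textbf{Step 3.} By (R1), the claim applies to $X_{y,r}$ for all $y\in B_1(o)$ and $r\le1$, with $v'=c(n)v$. The set $A:=B_1(o)\cap B_r(y)\cap\mathcal R_\rho(X_{y,r})$ is covered by $C(n,v)$ balls of radius $\epsilon\rho r$ centred in $A$, and $(*)$ applies to each of them. Thus almost all of $B_1(o)\cap B_r(y)$ is covered by cores with $\sum s_l^{n-3/2}\le Cr^{n-3/2}$ and by balls with $\sum r_i^{n-3/2}\le4^{-n}r^{n-3/2}$. Lemma \ref{lem:iterate}, applied to $B_1(o)$, finishes the proof. \hfill$\square$

\subsection{Proof of Corollary \ref{cor:harmonic}}

Fix $o\in M$ and a $k$-dimensional space of harmonic functions of growth of order at most $d$. Let $Q_R$ be the Gram matrix of a fixed basis in $L^2(B_R(o))$. It is positive definite for large $R$, and $\det Q_R=O(R^{k(2d+n)})$. So there are arbitrarily large $R$ with
\[
\det Q_{2R}\le2^{k(2d+n+1)}\det Q_R.
\]
For such an $R$, put $L:=\lceil d\rceil$, $R_j:=R+jR/L$ and $T_j:=\tr(Q_{R_j}Q_{R_{j+1}}^{-1})$ for $0\le j<L$. Two applications of the arithmetic-geometric mean inequality give
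\begin{equation}\label{eq:amgm}
\frac1L\sum_jT_j\ge k\left(\frac{\det Q_R}{\det Q_{2R}}\right)^{1/(kL)}\ge2^{-n-3}k.
\end{equation}

On the other hand, $T_j$ is the integral over $B_{R_j}(o)$ of $\sup f(x)^2$, where $f$ runs over the elements of our space with unit norm in $L^2(B_{R_{j+1}}(o))$. By the mean value inequality \cite{LS}, this supremum is at most $C/\vol(B_{R_{j+1}-\dist(o,x)}(x))$. For fixed $x$, the $i$-th index $j$ with $x\in B_{R_j}(o)$ satisfies $R_{j+1}-\dist(o,x)\ge iR/L$.

The integral of $1/\vol(B_r(\cdot))$ over a set is at most the number of balls of radius $r/2$ needed to cover it. So \eqref{eq:packing}, after scaling, gives
\[
\sum_jT_j\le C\sum_{i=1}^L\int_{B_{2R}(o)}\frac{\di\vol(x)}{\vol(B_{iR/L}(x))}\le C\sum_{i=1}^L\left(\frac{\vol(B_{2R}(o))}{R^n}\Bigl(\frac Li\Bigr)^n+\Bigl(\frac Li\Bigr)^{n-1}\right).
\]
Since $n\ge3$, the series $\sum i^{1-n}$ converges. Combining this with \eqref{eq:amgm} and letting $R\to\infty$, we obtain $k\le C(V_Md^{n-1}+d^{n-2})$. \hfill$\square$

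\end{document}
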